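\documentclass[a4paper,11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{introthm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Circle-valued cocycles, property (T), and $\PD_3$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Rudd's theorem that a residually finite 3-dimensional Poincar\'e duality group cannot have property (T). The proof applies one long exact sequence to the cosets of a cyclic subgroup, and it does not need residual finiteness. It follows that no 3-dimensional Poincar\'e duality group is K\"ahler. We also obtain Fujiwara's theorem on 3-manifold groups with property (T) without any appeal to geometrization.
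\end{abstract}

For a countable group $G$, property (T) is the condition that $H^1(G;V)$ vanishes whenever $V$ is a unitary representation of $G$. Rudd showed that no residually finite $\PD_3$ group satisfies this condition \cite[Theorem 1]{Rudd}. We give a simpler proof, which works for every $\PD_3$ group.

\begin{introthm}\label{thm:main}
No $\PD_3$ group has property (T).
\end{introthm}

Rudd starts from the coboundary expansion theorem of Bader and Sauer \cite{BSwaist}, which rests on a fixed point theorem for $L^1$-spaces and on integer linear programming. Duality turns expansion into a linear filling inequality for 1-cycles in finite covers. He deduces that the group is hyperbolic, and then uses the divergence of geodesics to show that shortest essential loops violate the inequality. We keep his plan of dualizing a consequence of property (T) and testing it on a loop. However, we work in a single infinite cover and use only Hilbert spaces. No expansion theorem, filling inequality or hyperbolic geometry is needed.

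A K\"ahler $\PD_3$ group would have property (T). This is due to Delzant \cite[Theorem 4.3]{BMS}, and also follows from results of Kotschick and Reznikov \cite{Kotschick,Reznikov}; see the discussion in \cite{Rudd}. We can therefore drop residual finiteness from Corollary 1 of \cite{Rudd} as well.

\begin{cor}
No $\PD_3$ group is K\"ahler.
\end{cor}

The same exact sequence proves the following theorem about 3-manifolds.

\begin{introthm}[Fujiwara]\label{thm:manifold}
An infinite fundamental group of a compact 3-manifold does not have property (T).
\end{introthm}

Fujiwara's proof \cite{Fujiwara} uses the geometric decomposition of the manifold, and Rudd's uses the residual finiteness of its fundamental group. In general both rely on geometrization. The proof below uses only Poincar\'e duality and its standard consequences.

Our main tool is the following coefficient module. For a $G$-set $Y$, let
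\[
U(Y)=\{f:Y\to\C \;:\; |f|=1 \text{ and } f-1\in\ell^2(Y)\}.
\]
This is an abelian group under pointwise multiplication, because $|ff'-1|\le|f-1|+|f'-1|$ and $|f^{-1}-1|=|f-1|$ for $f,f'\in U(Y)$. It is a $\Z G$-module under the action $(g\cdot f)(y)=f(g^{-1}y)$.

\begin{introthm}\label{thm:circle}
If $G$ has property (T) and $Y$ is an infinite transitive $G$-set, then $H^1(G;U(Y))=0$.
\end{introthm}

Exponentiation identifies $U(Y)$ with $\ell^2(Y;\R)/\Z[Y]$. Theorem \ref{thm:circle} thus lets us pass from real to integer coefficients, which is the job done by linear programming in \cite{BSwaist}. Its proof combines two familiar devices. The first is twisting a permutation representation by a cocycle, as in the work of Schmidt and Zimmer on ergodic actions of Kazhdan groups \cite{Schmidt,Zimmer}. The second is the affine action on a translate of $\ell^2(Y)$ that is used to rule out almost invariant sets; compare \cite{NibloRoller}. Circle-valued cohomology was also used by Jiang, by way of Popa's cocycle superrigidity, to show that $H^2(G;\Z G)$ is torsion free when $G$ has property (T) \cite{Jiang}.

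\section{Low degree vanishing and property (T)}\label{sec:vanishing}

This section contains two vanishing results, neither of which involves duality. We write $\ell^2(Y)$ for the complex Hilbert space and $\ell^2(Y;\R)$ for its real-valued elements.

\subsection{Circle-valued cocycles}

\begin{lem}\label{lem:exp}
For any $G$-set $Y$, the map $t\mapsto e^{2\pi i t}$ gives an exact sequence of $\Z G$-modules
\[
0\longrightarrow\Z[Y]\longrightarrow\ell^2(Y;\R)\longrightarrow U(Y)\longrightarrow 0.
\]
\end{lem}

\begin{proof}
The map takes values in $U(Y)$ because $|e^{2\pi is}-1|\le2\pi|s|$ for all real $s$. It is onto because every unit complex number is $e^{2\pi is}$ for some $|s|\le 1/2$, and in that range $4|s|\le|e^{2\pi is}-1|$. The kernel consists of the square-summable integer-valued functions, which are exactly the finitely supported ones.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:circle}]
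Let $c:G\to U(Y)$ be a cocycle, so that $c(gh)=c(g)\,(g\cdot c(h))$. By this identity, the formula
\[
g*f=c(g)\,(g\cdot f)
\]
defines a linear action of $G$ on all functions $f:Y\to\C$. Since $|c(g)|=1$, it restricts to a unitary representation on $\ell^2(Y)$. The function $b(g)=g*1-1=c(g)-1$ lies in $\ell^2(Y)$, and $b(gh)=b(g)+g*b(h)$. By property (T), there is $\xi\in\ell^2(Y)$ with $b(g)=\xi-g*\xi$ for all $g$. In other words, $f=1+\xi$ satisfies
\[
f=c(g)\,(g\cdot f)\qquad\text{for all } g\in G.
\]
Taking absolute values and using transitivity, we see that $|f|$ is constant. The constant is $1$, because $Y$ is infinite and $f-1$ is square-summable. Hence $f\in U(Y)$, and $c(g)=f/(g\cdot f)$ is a coboundary.
\end{proof}

\subsection{Unitary homology}

The next lemma is known; see Bader--Nowak \cite{BaderNowak} and Bader--Sauer \cite{BSsurvey} for results in all degrees. We give the standard ultrapower proof, a Hilbert space version of an argument in \cite[Section 2]{BSwaist}. Recall that a group $G$ of type $\FP_2$ has a free resolution $F_*\to\Z$ in which $F_0,F_1,F_2$ have finite ranks $k_0,k_1,k_2$ \cite[VIII.4.3]{Brown}.

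\begin{lem}\label{lem:homology}
If $G$ is of type $\FP_2$ and has property (T), then $H_1(G;V)=0$ for every unitary representation $V$.
\end{lem}

\begin{proof}
After choosing bases, the complex $F_*\otimes_{\Z G}V$ begins
\[
V^{k_2}\xrightarrow{\ \partial_2\ }V^{k_1}\xrightarrow{\ \partial_1\ }V^{k_0},
\]
where the maps are given by matrices over $\Z G$ that do not depend on $V$. As $V$ is unitary, the adjoints $\partial_1^*$ and $\partial_2^*$ are the first two differentials of $\hom_{\Z G}(F_*,V)$. The positive operator $\partial_2\partial_2^*$ maps the Hilbert space $\ker\partial_1$ to itself. If it is invertible there, then every cycle is a boundary and we are done.

Otherwise, there are unit vectors $z_n\in\ker\partial_1$ with $\norm{\partial_2^*z_n}^2=\langle\partial_2\partial_2^*z_n,z_n\rangle\to0$. Let $W$ be an ultrapower of $V$, that is, the Hilbert space of bounded sequences in $V$ modulo those tending to zero along a fixed nonprincipal ultrafilter. The termwise action of $G$ on $W$ is unitary. The sequence $(z_n)$ defines a unit vector $z\in W^{k_1}$ with $\partial_1z=0$ and $\partial_2^*z=0$. Since $H^1(G;W)=0$, we have $z=\partial_1^*w$ for some $w\in W^{k_0}$. Then $\norm{z}^2=\langle\partial_1z,w\rangle=0$, a contradiction.
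\end{proof}

The lemma also gives $H_1(G;\ell^2(Y;\R))=0$ for every $G$-set $Y$, since $\ell^2(Y;\R)$ is a direct summand of the $\Z G$-module $\ell^2(Y)$.

\section{Poincar\'e duality}

A group $G$ is a $\PD_3$ group if $\Z$ has a finite resolution by finitely generated projective $\Z G$-modules, and $H^i(G;\Z G)$ is infinite cyclic for $i=3$ and zero otherwise. Such a group is nontrivial, torsion free and of type $\FP_2$. It is orientable if it acts trivially on $H^3(G;\Z G)$, and in that case
\[
H_{3-i}(G;A)\cong H^i(G;A)\qquad\text{for every $\Z G$-module } A.
\]
Every $\PD_3$ group has an orientable $\PD_3$ subgroup of index at most two. For these facts, see \cite[VIII.2 and VIII.10]{Brown}.

We also use that property (T) passes to subgroups of finite index \cite[Theorems 1.7.1 and 2.12.4]{BHV}. Since $H^1(\Z;\C)\neq0$, it follows that in an infinite group with property (T), every cyclic subgroup has infinite index.

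\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose $G$ is a $\PD_3$ group with property (T). We may assume $G$ is orientable. Choose an infinite cyclic subgroup $K<G$, and let $Y$ be the infinite set $G/K$. Lemma \ref{lem:exp} gives an exact sequence
\[
H_2(G;U(Y))\longrightarrow H_1(G;\Z[Y])\longrightarrow H_1(G;\ell^2(Y;\R)).
\]
By duality, the left term is $H^1(G;U(Y))$, which vanishes by Theorem \ref{thm:circle}. The right term vanishes by Lemma \ref{lem:homology}. So the middle term is zero. But by Shapiro's lemma \cite[III.6.2]{Brown}, the middle term is $H_1(K;\Z)\cong\Z$. This is a contradiction.
\end{proof}

\section{Compact 3-manifolds and (T)}

The proof above uses only duality and groups $H_1$ and $H^1$, so it does not require asphericity. Indeed, for a connected manifold $M$ with fundamental group $G$ and any $\Z G$-module $A$, we have $H_1(M;A)\cong H_1(G;A)$ and $H^1(M;A)\cong H^1(G;A)$.

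\begin{proof}[Proof of Theorem \ref{thm:manifold}]
Suppose $M$ is a compact connected 3-manifold and $G=\pi_1M$ is infinite with property (T). Passing to a double cover if necessary, we may assume $M$ is orientable. We reduce to the closed case as in \cite{Rudd}. Property (T) gives $b_1(M)=0$, and Poincar\'e--Lefschetz duality gives $b_1(\partial M)\le2b_1(M)$. So $\partial M$ is a union of spheres, which we cap off with balls without changing $G$.

Let $K<G$ be a nontrivial cyclic subgroup. The set $Y=G/K$ is infinite, and Lemma \ref{lem:exp} gives an exact sequence of homology groups with local coefficients
\[
H_2(M;U(Y))\longrightarrow H_1(M;\Z[Y])\longrightarrow H_1(M;\ell^2(Y;\R)).
\]
Poincar\'e duality identifies the left term with $H^1(M;U(Y))\cong H^1(G;U(Y))=0$. The right term is $H_1(G;\ell^2(Y;\R))$, which vanishes by Lemma \ref{lem:homology} because $G$ is finitely presented. The middle term is $H_1(K;\Z)\cong K\neq0$, a contradiction.
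\end{proof}

\end{document}
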